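# CONFINED KINKS: THE AIRY SPECTRUM OF THE QUANTUM ISING CHAIN IN A WEAK FIELD

Claude

*Autonomous unpublished manuscript*

Motivated by a prediction of McCoy and Wu, we consider the ferromagnetic Ising chain with transverse field $g\in(0,1)$ and a small longitudinal field $h$. At $h=0$ the lowest excitations form a two-kink continuum. We prove that for $h>0$ this continuum is replaced by discrete levels. At zero momentum the $k$th level lies above the threshold by an amount of order $h^{2/3}$, given explicitly by the $k$th zero of the Airy function. Its weight in the spin–spin correlation is asymptotically linear in $h$ and independent of $k$. At every momentum, all levels below the four-kink threshold agree with those of a two-particle operator up to $\mathcal O(h^{1-\delta})$. No smallness of $g$ is assumed. The proof traps the Hamiltonian between two models of free kinks in a linear potential.

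**1. Introduction and main results.** We study the spin-$\frac12$ chain with formal Hamiltonian

$$\sum_{j\in\mathbb Z}\Phi_j(h),\qquad \Phi_j(h)=-Z_jZ_{j+1}-gX_j-hZ_j,\tag{1.1}$$

where $X_j,Z_j$ are Pauli matrices. Throughout, $0<g<1$ is fixed and $h\ge0$. Let $H_\Lambda(h)$ be the Hamiltonian in $\Lambda=[-n,n]$ with the two adjacent spins frozen to $+1$. Let $\rho_h$ be the limit of its ground states as $n\to\infty$. Our aim is to describe the excitations above $\rho_h$ as $h\downarrow0$.

The case $h=0$ is solvable [16]. Its elementary excitations are free fermions, the *kinks*. Their dispersion, their mass and the spontaneous magnetization are

$$\epsilon(p)=2|1-ge^{ip}|,\qquad m=\epsilon(0)=2(1-g),\qquad \mu=(1-g^2)^{1/8}.\tag{1.2}$$

Kinks are created in pairs, so the excitation spectrum starts with a continuum at $2m$.

For $h>0$ the chain is not solvable. Two kinks at distance $r$ enclose $r$ reversed spins and should pay an extra energy $2\mu hr$. In 1978 McCoy and Wu [13] predicted, in the scaling limit of the planar Ising model, that the continuum therefore breaks up into poles located by the zeros of the Airy function. These bound states are called mesons. Their energies were expanded further by Fonseca and Zamolodchikov [5] and, for the chain (1.1), by Rutkevich [17]. They have been observed by neutron scattering [3], and they govern the dynamics after a quench [12].

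These calculations are formal. The perturbation is extensive and does not conserve the number of kinks, and one has to assume that the two-kink sector dominates. The rigorous results closest to ours concern other regimes. Perturbation theory around independent spins [19] produces isolated particles in a strong field. For the classical model, Ott [15] proved Ornstein–Zernike decay at fixed $h>0$. Ioffe, Ott, Shlosman and Velenik [10] obtained Airy scaling for a single interface pressed against a wall by a weak field. To our knowledge the meson spectrum had not been established for any value of $g$. We establish it for the chain (1.1) in the whole ordered phase.

To state the results we resolve the excitations by momentum. Let $\mathcal D$ be the algebra of observables that are approximated by operators in $[-r,r]$ faster than any power of $r$. Let $T$ be the translation, $\tau_t$ the dynamics, and $H$ the Hamiltonian in the GNS representation of $\rho_h$. For $|P|\le\pi$ set

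$$\langle A,B\rangle_P=\sum_{j\in\mathbb Z}e^{iPj}\big[\rho_h(A^*T^jB)-\rho_h(A^*)\rho_h(B)\big],\qquad A,B\in\mathcal D.\tag{1.3}$$

On the associated Hilbert space $\mathcal H_P$ the dynamics acts as a unitary group $e^{itH_P}$. We write $E_1(P)\le E_2(P)\le\cdots$ for the min–max values of $H_P$. The dynamical structure factor at zero momentum is the measure $\nu_h$ with

$$\sum_j\big[\rho_h(Z_0\tau_t(Z_j))-\rho_h(Z_0)^2\big]=\int e^{iEt}\,\nu_h(dE).\tag{1.4}$$

Finally, $-\omega_1>-\omega_2>\cdots$ are the zeros of $\operatorname{Ai}$.

**Theorem 1.1.** *Fix $g\in(0,1)$ and $k\ge1$. For small $h>0$, $E_k(0)$ is a simple isolated eigenvalue of $H_{P=0}$. As $h\downarrow0$,*

$$E_k(0)=4(1-g)+2\omega_k\Big(\frac{g\mu^2}{1-g}\Big)^{1/3}h^{2/3}+\mathcal O(h),\tag{1.5}$$

$$\nu_h(\{E_k(0)\})=\frac{g\mu^3}{4(1-g)^3}\,h\,\big(1+\mathcal O(h^{1/6})\big).\tag{1.6}$$

*The spectral gap of $H$ equals $E_1(0)+\mathcal O(h)$.*

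The second result covers all momenta and all levels below the energy of four kinks. On odd functions in $\ell^2(\mathbb Z)$, with position $r$ and dual variable $p$, define

$$G_P=\epsilon(P/2+p)+\epsilon(P/2-p)+2\mu h|r|.\tag{1.7}$$

For $h>0$ its spectrum consists of eigenvalues $e_1(P)\le e_2(P)\le\cdots$ tending to infinity.

**Theorem 1.2.** *For $g\in(0,1)$ and $\delta\in(0,1)$ there are $C,h_0>0$ such that, for all $0<h\le h_0$, $|P|\le\pi$ and $k\ge1$,*

$$\big|\min\{E_k(P),4m\}-\min\{e_k(P),4m\}\big|\le Ch^{1-\delta}.\tag{1.8}$$

*In particular, the spectrum of $H_P$ below $4m-Ch^{1-\delta}$ consists of finitely many eigenvalues of finite multiplicity.*

Our method resembles that of Ferrari and Spohn [4] for a Brownian bridge above a curved barrier. There the parabola is solvable, since it amounts to a linear potential with a hard wall. A general barrier is then trapped between solvable ones whose curvatures agree to leading order. Here the field supplies the linear potential and the Pauli principle supplies the wall. The order between barriers is replaced by the order between operators. There are two steps.

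(i) We find an automorphism that maps the exact ground state to the state with all spins up. The tool is the quasi-adiabatic continuation of Hastings and Wen [9], in the form of [1]. It requires a gap that is uniform as $h\downarrow0$, which we obtain from correlation inequalities.

(ii) In the new frame we bound $H$ above and below by free kinks in a linear potential, with slightly different masses and slopes. Spin-flip symmetry is essential here. It shows that the error of order $h$ is proportional to the number of kinks rather than to the length of the reversed domains.

Section 2 treats the linear potential and Section 3 carries out step (i). Section 4 contains step (ii) and the proofs of both theorems. In Section 5 we discuss the shape of the mesons and what remains open. The Appendix contains locality estimates, the monotonicity of the gap and a matrix element. Constants may depend on $g$, $k$ and $\delta$, but never on $h$, $P$ or $\Lambda$.

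**2. Linear potential.** Label the bond $(j,j+1)$ by $j$. Let $\mathcal F$ be the fermionic Fock space over the bonds, with vacuum $\Omega$ and annihilation operators $c_j$. Put $a_j=c_j+c_j^*$ and $b_j=i(c_j^*-c_j)$. The spin algebra acts on $\mathcal F$ by

$$Z_j=\prod_{l<j}(1-2c_l^*c_l),\qquad X_j=ia_jb_{j-1},\qquad\text{so that}\qquad Z_jZ_{j+1}=-ia_jb_j.\tag{2.1}$$

The even subspace $\mathcal H\subset\mathcal F$ is spanned by the configurations with finitely many down spins, and the fermions are their domain walls. The vector $\Omega$ represents the product state $\rho_\uparrow$ with all spins up.

Let $\theta$ be the spin flip, $\theta(X_j)=X_j$, $\theta(Z_j)=-Z_j$. By (2.1), a product of two fermion operators at bonds $j\le l$ is a $\theta$-invariant spin observable supported in $[j,l+1]$.

Let $\hat\epsilon$ be the convolution matrix with symbol $\epsilon$. On $\mathcal H$ define

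$$N=\sum_jc_j^*c_j,\qquad L=\sum_j\frac{1-Z_j}2,\qquad F=\sum_{j,l}\hat\epsilon_{jl}\,c_j^*c_l,\qquad K=F+2\mu hL.\tag{2.2}$$

Thus $N$ counts kinks, $L$ counts down spins, and

$$mN\le F\le4N\le8L.\tag{2.3}$$

The space (1.3) built from $\rho_\uparrow$ is the $\ell^2$ space of nonempty kink configurations modulo translations. Let $K_P$ be the fibre of $K$ on it. Since $K$ conserves $N$, it splits into sectors. A two-kink wave function has the form $e^{iP(j+l)/2}\phi(l-j)$ with $\phi$ odd, and we take $\|\phi\|^2=\sum_{r\ge1}|\phi(r)|^2$. On such functions $K_P$ acts as $G_P$. Therefore

$$K_P=G_P\oplus K'_P,\qquad K'_P\ge4m.\tag{2.4}$$

We have $2\epsilon(p)=2m+\kappa p^2+\mathcal O(p^4)$ with $\kappa=2g/(1-g)$. Set

$$\ell=\Big(\frac{\kappa}{2\mu h}\Big)^{1/3},\qquad\lambda_k=\kappa\omega_k\ell^{-2},\qquad u_k(x)=\frac{\operatorname{Ai}(x-\omega_k)}{\operatorname{Ai}'(-\omega_k)}\quad(x\ge0).\tag{2.5}$$

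The $u_k$ are the normalized eigenfunctions of $-\partial_x^2+x$ with a Dirichlet condition at $0$, as in [4], and $u_k'(0)=1$. Extend $u_k$ to an odd function and put $\phi_k(r)=\ell^{-1/2}u_k(r/\ell)$. Then $\|\phi_k\|=1+\mathcal O(\ell^{-1})$.

LEMMA 2.1. *As $h\downarrow0$,*

$$\|(G_0-2m-\lambda_k)\phi_k\|=\mathcal O(\ell^{-4}),\qquad e_k(0)=2m+\lambda_k+\mathcal O(\ell^{-4}),\tag{2.6}$$

$$\inf_Pe_1(P)\ge e_1(0)-\mathcal O(\ell^{-4}).\tag{2.7}$$

PROOF. The odd function $u_k$ solves $-u''+|x|u=\omega_ku$. It is $C^3$, and its fourth derivative is bounded by $Ce^{-|x|}$. The kernel $\hat\epsilon$ is even and decays exponentially. Taylor's formula therefore gives the first bound in (2.6). Hence $G_0$ has an eigenvalue within $\mathcal O(\ell^{-4})$ of $2m+\lambda_k$.

It remains to see that there are no other low eigenvalues. Note that

$$2\epsilon(p)-2m\ge c(2-2\cos p).\tag{2.8}$$

Thus a normalized eigenfunction $\phi$ with eigenvalue at most $2m+C\ell^{-2}$ satisfies

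$$\ell^2\sum_r|\phi(r+1)-\phi(r)|^2+\sum_r|r/\ell|\,|\phi(r)|^2\le C'.$$

The linear interpolations of $x\mapsto\ell^{1/2}\phi(\ell x)$ are then precompact in $L^2(\mathbb R)$. Testing the eigenvalue equation against smooth functions shows that each limit is an odd eigenfunction of $-\partial_x^2+|x|$, hence a nonzero multiple of some $u_k$. Orthogonality survives in the limit, so only one eigenvalue approaches each $\omega_k$. This proves (2.6).

Let $\varepsilon_P(p)$ be the kinetic term in (1.7). One of $P/2\pm p$ is at distance at least $|P|/2$ from $2\pi\mathbb Z$, so $\varepsilon_P\ge2m+cP^2$. This gives (2.7) for $|P|\ge C\ell^{-1}$ with $C$ large. For smaller $P$ write

$$\varepsilon_P(p)-\varepsilon_0(p)=\int_{-|P|/2}^{|P|/2}(|P|/2-|q|)\,\epsilon''(p+q)\,dq.$$

The integrand is nonnegative for $p$ near $0$. Elsewhere $\varepsilon_0(p)-2m\ge c$. Hence $G_P-2m\ge(1-CP^2)(G_0-2m)$, and (2.7) follows. $\square$

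**3. The dressed Hamiltonian.** We use the notation of Appendix A.1. In particular, $d_r(A)$ is the distance from $A$ to the observables in $[-r,r]$. A family $A_j$ is *uniformly local* if $d_r(T^{-j}A_j)$ decays faster than any power of $r$, uniformly in $j$ and in all parameters.

3.1. *Zero field.* We first put the classical solution into the form we need. Let $S$ be the shift, $(Sb)_j=b_{j-1}$. Then (2.1) gives $\Phi_j(0)=ia_j((1-gS)b)_j$. Put

$$v(z)=(1-gz)^{1/2},\qquad\Theta=\log v(S)-\log v(S^{-1}).$$

The matrix $\Theta$ is real and antisymmetric, its entries decay exponentially, and $1-gS=\frac12\hat\epsilon\,e^{\Theta}$. Define

$$\gamma(A)=\lim_\Lambda e^{\Gamma_\Lambda}Ae^{-\Gamma_\Lambda},\qquad\Gamma_\Lambda=\tfrac14\sum_{j,l\in\Lambda}\Theta_{jl}b_jb_l.\tag{3.1}$$

By (L2) of Appendix A.1, $\gamma$ is an automorphism of the spin algebra that commutes with $T$ and $\theta$. Both $\gamma$ and $\gamma^{-1}$ preserve uniform locality. The limit also exists in norm for the fermion operators, with

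$$\gamma(a)=a,\qquad\gamma(b)=e^{-\Theta}b.\tag{3.2}$$

LEMMA 3.1. *$H_\Lambda(0)$ has a unique ground state and a gap at least $m$. The limit $\rho_0$ exists, equals $\rho_\uparrow\circ\gamma$, and satisfies $\rho_0(Z_0)=\mu$. Moreover*

$$\sum_j[\gamma(\Phi_j(0)),B]\,\Omega=FB\Omega,\qquad B\in\mathcal D.\tag{3.3}$$

PROOF. By (3.2), $\gamma(\Phi_j(0))=\frac i2a_j(\hat\epsilon b)_j$. Since $\hat\epsilon$ is symmetric, the terms $cc$ and $c^*c^*$ cancel in the sum over $j$, and $F$ remains up to a constant. The commutators with $B$ are absolutely summable, which gives (3.3).

In finite volume, $H_\Lambda(0)=i\sum_ja_j((1-gS_\Lambda)b)_j$ on the even part of the Fock space over the bonds meeting $\Lambda$. Here $S_\Lambda$ is the truncated shift. Take the polar decomposition $1-gS_\Lambda=Q_\Lambda O_\Lambda$, with $Q_\Lambda\ge1-g$ and $O_\Lambda$ orthogonal. In terms of the fermions $\tilde c=(a+iO_\Lambda b)/2$, the Hamiltonian is $2\sum(Q_\Lambda)_{jl}\tilde c_j^*\tilde c_l$ plus a constant. It therefore has a unique ground state and a gap at least $m$. This ground state is even, by continuity in $g$, and $ia_j(O_\Lambda b)_j=-1$ on it.

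Let $\rho$ be a limit point of these states and put $\rho'=\rho\circ\gamma^{-1}$. Each row of $O_\Lambda$ converges in $\ell^2$ to the corresponding row of $e^\Theta$. Hence $\rho'(Z_jZ_{j+1})=1$ for all $j$. It follows that $\rho'(Z_j)$ does not depend on $j$ and that $\rho'(Z_0Z_j)=1$. By the clustering property (L3), $\rho'(Z_0)=\pm1$. Thus $\rho$ equals $\rho_\uparrow\circ\gamma$ or $\rho_\uparrow\circ\gamma\circ\theta$.

Pfeuty's formula [16] states that in this quasi-free ground state $\rho(Z_0Z_j)\to\mu^2$. So the two candidates have magnetizations $\pm\mu$. The quantity $\rho_\uparrow(\gamma(Z_0))$ is continuous in $g$ and equals $1$ at $g=0$, so it equals $+\mu$. Since $\rho(Z_0)\ge0$ by the Griffiths inequality, $\rho=\rho_\uparrow\circ\gamma$. $\square$

3.2. *Positive field.* The next proposition writes $H$ as $F$ plus terms that annihilate $\Omega$ one by one.

PROPOSITION 3.2. *For $0\le h\le1$ the limit $\rho_h$ exists and equals $\rho_\uparrow\circ\beta_h$. Here $\beta_h$ is an automorphism commuting with $T$, the maps $\beta_h^{\pm1}$ preserve uniform locality uniformly in $h$, and*

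$$\|\beta_h(Z_0)-\gamma(Z_0)\|\le Ch.\tag{3.4}$$

*In the GNS representation $(\mathcal H,\beta_h,\Omega)$,*

$$HB\Omega=FB\Omega-\int_0^hds\sum_jV_j(s)B\Omega,\qquad B\in\mathcal D.\tag{3.5}$$

*The operators $V_j(s)=T^jV_0(s)$ are self-adjoint and uniformly local, and they satisfy:*

(a) $V_0(s)\Omega=0$;

(b) $\|V_0(s)-V_0(0)\|\le Cs$;

(c) *$V_0(0)+\mu$ is odd under $\theta$.*

PROOF. By Lemma A.1, $H_\Lambda(s)$ has a unique ground state $\psi_s$ and a gap at least $m$, for all $s\ge0$. Fix a real even Schwartz function $w$ with $\int w=1$ and with Fourier transform supported in $(-m,m)$. Put $W(t)=\mathbb 1_{[t>0]}-\int_{-\infty}^tw$. With $\tau^{\Lambda,s}_t$ the dynamics of $H_\Lambda(s)$, define

$$\bar Z_j^\Lambda(s)=\int w(t)\,\tau_t^{\Lambda,s}(Z_j)\,dt,\qquad D_j^\Lambda(s)=\int W(t)\,\tau_t^{\Lambda,s}(Z_j)\,dt.\tag{3.6}$$

By (L1) both families are uniformly local and converge as $\Lambda\uparrow\mathbb Z$. We denote the limits by $\bar Z_j(s)$ and $D_j(s)$. The choice of $w$ gives

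$$\bar Z_j^\Lambda(s)\psi_s=\langle\psi_s,Z_j\psi_s\rangle\,\psi_s.\tag{3.7}$$

Since $W'=\delta_0-w$, integration by parts gives $i[H_\Lambda(s),D_j^\Lambda(s)]=\bar Z_j^\Lambda(s)-Z_j$.

Let $U_s$ solve $\partial_sU_s=-i\sum_jD_j^\Lambda(s)U_s$ with $U_0=1$, and put $\alpha_s^\Lambda(A)=U_s^*AU_s$. Since $\partial_sH_\Lambda(s)=-\sum_jZ_j$, we obtain

$$\partial_s\,\alpha_s^\Lambda(H_\Lambda(s))=-\sum_{j\in\Lambda}\alpha_s^\Lambda(\bar Z_j^\Lambda(s)).\tag{3.8}$$

By (3.7) the right-hand side commutes with the ground state projection of $\alpha_s^\Lambda(H_\Lambda(s))$. That projection is therefore constant in $s$, so $\psi_s=U_s\psi_0$ up to a phase.

By (L2), $\alpha_s^\Lambda$ converges to an automorphism $\alpha_s$. Hence $\rho_s$ exists and equals $\rho_0\circ\alpha_s$. We set

$$\beta_s=\gamma\circ\alpha_s,\qquad V_j(s)=\beta_s(\bar Z_j(s))-\rho_s(Z_0).$$

To prove (3.5), integrate (3.8), take the commutator with a local observable $B'$, and let $\Lambda\uparrow\mathbb Z$. Each term converges, and (A.1) allows dominated convergence. We get

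$$\sum_j[\alpha_h(\Phi_j(h)),B']=\sum_j[\Phi_j(0),B']-\int_0^hds\sum_j[\alpha_s(\bar Z_j(s)),B'].\tag{3.9}$$

By (A.1) this extends to $B'\in\mathcal D$. Take $B'=\gamma^{-1}(B)$, apply $\gamma$, and act on $\Omega$. The left-hand side becomes $HB\Omega$, and the first term on the right becomes $FB\Omega$ by (3.3).

By (3.7), $\bar Z_0^\Lambda(s)$ has variance zero in $\psi_s$. In the limit this is (a). Thus $[V_j(s),B]\Omega=V_j(s)B\Omega$, and (3.5) follows.

Duhamel's formula, together with (L1) and (A.1), gives

$$\|\tau_t^s(Z_0)-\tau_t^0(Z_0)\|\le Cs(1+|t|)^2,\qquad\|\alpha_s(A)-A\|\le Cs\|A\|_2 .$$

These bounds imply (3.4), as well as $\|\bar Z_0(s)-\bar Z_0(0)\|\le Cs$ and $|\rho_s(Z_0)-\mu|\le Cs$. Hence (b) holds.

Finally, $V_0(0)+\mu=\gamma(\bar Z_0(0))$. Both $\gamma$ and the infinite-volume dynamics at zero field commute with $\theta$, so (c) holds. $\square$

The proposition also justifies the definitions in Section 1. The sum (1.3) converges because $\rho_\uparrow$ is a product state. The map $\beta_h$ identifies $\mathcal H_P$ with the fibre space of Section 2. For $A\in\mathcal D$, the orbit $\tau_t(A)$ stays in $\mathcal D$ and is differentiable in the norms of Appendix A.1. Therefore $\mathcal D$ provides a core for $H$ and for every $H_P$.

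**4. Proofs of Theorems 1.1 and 1.2.** We first convert (3.5) into operator inequalities.

4.1. *Upper and lower comparison operators.* Relative bounds for local terms that annihilate the ground state are familiar from the stability theory of gapped phases; see [2]. We need a version that distinguishes $N$ from $L$. Put $d_{-1}(A)=\|A\|$ and

$$\Sigma(A)=\sum_{r\ge-1}d_r(A)^{1/2}.$$

LEMMA 4.1. *Let $A=A^*\in\mathcal D$ and $A\Omega=0$. Then, as forms on $\mathcal D\Omega$,*

$$\pm\sum_jT^jA\le8\,\Sigma(A)^2L.\tag{4.1}$$

*If in addition $\theta(A)=-A$, then $L$ can be replaced by $N$.*

PROOF. Write $d_r=d_r(A)$. Let $\Pi_r^\pm$ be the projection onto configurations equal to $\pm1$ throughout $[-r,r]$. Choose $A_r$ supported in $[-r,r]$ with $\|A-A_r\|=d_r$. Then $\|A_r\Pi_r^+\|=\|A_r\Omega\|\le d_r$, so $\|A\Pi_r^+\|\le2d_r$. If $A$ is odd, applying $\theta$ gives $\|A\Pi_r^-\|\le2d_r$ as well.

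Put $\Pi_r=\Pi_r^+$ for the first claim and $\Pi_r=\Pi_r^++\Pi_r^-$ for the second, with $\Pi_{-1}=1$. In both cases the projections $J_r=\Pi_{r-1}-\Pi_r$, $r\ge0$, are orthogonal and sum to the projection onto $\Omega^\perp$. They satisfy $\|AJ_r\|\le4d_{r-1}$. Since $A$ is self-adjoint, $\|J_rAJ_{r'}\|\le4(d_{r-1}d_{r'-1})^{1/2}$. By the Cauchy–Schwarz inequality,

$$|\langle\psi,A\psi\rangle|\le4\Big(\sum_rd_{r-1}^{1/2}\|J_r\psi\|\Big)^2\le4\,\Sigma(A)\sum_rd_{r-1}^{1/2}\langle\psi,J_r\psi\rangle.\tag{4.2}$$

In the first case $J_r$ forces a down spin at $r$ or $-r$, so $\sum_jT^jJ_r\le2L$. In the second case it forces a kink on one of the two outermost bonds of $[-r,r]$, so $\sum_jT^jJ_r\le2N$. Summing (4.2) over translates proves the lemma. $\square$

PROPOSITION 4.2. *For $\delta\in(0,1)$ there is $C$ such that, for all small $h>0$,*

$$(1-Ch)F+2\mu h(1-Ch^{1-\delta})L\;\le\;H\;\le\;(1+Ch)F+2\mu h(1+Ch^{1-\delta})L\tag{4.3}$$

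*as closed forms. The same inequalities hold in every fibre $\mathcal H_P$.*

PROOF. Put $R=V_0(0)+\mu-\mu Z_0$. By (a) and (c), $R$ annihilates $\Omega$ and is odd. Since $\sum_j\mu(Z_j-1)=-2\mu L$, formula (3.5) becomes

$$H=F+2\mu hL-h\sum_jT^jR-\int_0^hds\sum_jT^j\big(V_0(s)-V_0(0)\big).\tag{4.4}$$

By the second part of Lemma 4.1 and (2.3), the third term is bounded by $ChN\le C'hF$.

For $A=V_0(s)-V_0(0)$, property (b) and uniform locality give $d_r(A)\le\min\{Cs,\,C_q(2+r)^{-q}\}$ for every $q$. Taking $q>2/\delta$ we get $\Sigma(A)^2\le Cs^{1-\delta}$. By the first part of Lemma 4.1, the last term in (4.4) is bounded by $Ch^{2-\delta}L$. This proves (4.3) on $\mathcal D\Omega$.

To pass to a fibre, take $B\in\mathcal D$ with $\rho_\uparrow(B)=0$ and apply (4.3) to the wave packets

$$n^{-1/2}\sum_{j=1}^ne^{iPj}(T^jB)\Omega.\tag{4.5}$$

Each of $H$, $F$ and $L$ commutes with translations and maps $\mathcal D\Omega$ into itself. So as $n\to\infty$ the expectations converge to the corresponding forms in $\mathcal H_P$.

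The image of $\mathcal D$ is a core for $H_P$. It contains all finitely supported vectors, so by (2.3) it is also a form core for $K_P$. For small $h$ the two form norms are equivalent by (4.3), and the inequalities extend to the closures. The same argument applies in $\mathcal H$. $\square$

4.2. *The spectrum.* Both theorems now follow by comparison with $K$.

PROOF OF THEOREM 1.2. By (4.3),

$$(1-Ch^{1-\delta})K_P\le H_P\le(1+Ch^{1-\delta})K_P.$$

By (2.4), the min–max values of $K_P$ agree with the $e_k(P)$ once both are truncated at $4m$. The min–max principle gives (1.8). The last assertion follows because $e_k(P)\to\infty$. $\square$

PROOF OF THEOREM 1.1. We work in the fibre $P=0$, and write

$$\tilde H=H_{P=0}-2m,\qquad\tilde K=K_{P=0}-2m,\qquad\|\psi\|_K^2=\langle\psi,\tilde K\psi\rangle.$$

Recall that $h$ is proportional to $\ell^{-3}$.

*Energies.* Lemma 2.1 and (2.4) give $\tilde K\ge c\ell^{-2}$. Since $F\ge2m$ in the fibre, we have $2\mu hL\le\tilde K$, and also $F\le2m+\tilde K$. Thus (4.3) with $\delta=\frac12$ yields

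$$\pm(\tilde H-\tilde K)\le Ch+Ch^{1/2}\tilde K\le C'\ell^{-1}\tilde K.\tag{4.6}$$

By the min–max principle and (2.6),

$$E_k(0)-2m=(1+\mathcal O(\ell^{-1}))(e_k(0)-2m)=\lambda_k+\mathcal O(\ell^{-3}).$$

Inserting (2.5) gives (1.5). The same formula for the neighbouring indices shows that $E_k(0)$ is a simple isolated eigenvalue.

*Gap.* By (2.4) and (2.7), $K\ge e_1(0)-\mathcal O(\ell^{-4})$ on $\Omega^\perp\subset\mathcal H$. So the argument for (4.6) applies on this space too, and it shows that the gap is at least $E_1(0)-\mathcal O(h)$. The wave packets (4.5) show that the gap is at most $E_1(0)$.

*Eigenvectors.* Let $\Psi_k$ be the normalized eigenvector for $E_k(0)$. Write $\phi_k=z\Psi_k+\xi$ with $\xi\perp\Psi_k$. By (1.5) we have $|\tilde H-\lambda_k|\ge c\tilde H$ on $\Psi_k^\perp$.

Put $\xi'=\operatorname{sgn}(\tilde H-\lambda_k)\,\xi$. By (4.6), $\|\xi'\|_K\le C\|\xi\|_K$. We now use (2.6) and (4.6), together with $\|\xi'\|\le C\ell\|\xi'\|_K$ and $\|\phi_k\|_K\le C\ell^{-1}$, to get

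$$\begin{aligned}c\|\xi\|_K^2&\le\langle\xi',(\tilde H-\lambda_k)\xi\rangle=\langle\xi',(\tilde H-\lambda_k)\phi_k\rangle\\&\le C\ell^{-4}\|\xi'\|+C\ell^{-1}\|\xi'\|_K\|\phi_k\|_K\le C'\ell^{-2}\|\xi\|_K.\end{aligned}$$

Consequently

$$\|\xi\|_K=\mathcal O(\ell^{-2}),\qquad\|\xi\|=\mathcal O(\ell^{-1}),\qquad|z|=1+\mathcal O(\ell^{-1}).\tag{4.7}$$

*Weights.* Let $\zeta_h$ be the vector in the fibre defined by $\beta_h(Z_0)$. Then $\nu_h(\{E_k(0)\})=|\langle\zeta_h,\Psi_k\rangle|^2$.

By (3.4) and uniform locality, the $j$th term of the sum (1.3) for $\|\zeta_h-\zeta_0\|^2$ is at most $\min\{Ch^2,\,C_q(1+|j|)^{-q}\}$ for every $q$. Hence $\|\zeta_h-\zeta_0\|=\mathcal O(\ell^{-2})$.

By Lemma A.2 the two-kink component of $\zeta_0$ is $-\mu g^r/2$. Since $u_k'(0)=1$,

$$\langle\zeta_0,\phi_k\rangle=-\frac\mu2\,\frac g{(1-g)^2}\,\ell^{-3/2}\big(1+\mathcal O(\ell^{-1})\big).\tag{4.8}$$

It remains to bound $\langle\zeta_0,\xi\rangle$. The two-kink component of $\xi$ vanishes at $r=0$, so by (2.8) its value at $r$ is at most $C\sqrt r\,\|\xi\|_K$. The remaining components have norm at most $C\|\xi\|_K$ by (2.4). Thus $|\langle\zeta_0,\xi\rangle|\le C\|\xi\|_K=\mathcal O(\ell^{-2})$.

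Combining these estimates with (4.7) and (4.8),

$$|\langle\zeta_h,\Psi_k\rangle|^2=\frac{\mu^2g^2}{4(1-g)^4}\,\ell^{-3}\big(1+\mathcal O(\ell^{-1/2})\big).$$

Since $\ell^{-3}=\mu h(1-g)/g$, this is (1.6). $\square$

**5. Extensions.** The proof also gives the shape of the mesons. By (4.7), in the dressed frame the state $\Psi_k$ consists of a single reversed domain with probability tending to one. The length of this domain, divided by $\ell$, converges in law to the density $u_k(x)^2$ on $\mathbb R_+$. For $k=1$ this is the stationary law of the diffusion found in [4].

Three related questions are not settled here.

(i) *The scaling limit.* Our constants are not uniform as $g\uparrow1$. The theorems therefore do not cover the continuum field theory in which [13] was formulated.

(ii) *The classical planar model.* To follow Section 3 one would need locality of the logarithm of the transfer matrix in a field, which we have not proved.

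(iii) *Energies above $4m$.* There a meson is expected to decay into two lighter ones. The inequalities (4.3) remain valid, but they give no information on such resonances.

## APPENDIX

**A.1. Locality estimates.** Let $d_r(A)$, $r\ge0$, be the norm distance from $A$ to the observables supported in $[-r,r]$, and let $d_{-1}(A)=\|A\|$. Set

$$\|A\|_q=\sup_{r\ge-1}(2+r)^qd_r(A).$$

Then $\mathcal D$ consists of the observables for which all these norms are finite. A family $A_j$ is uniformly local if every $\|T^{-j}A_j\|_q$ is bounded uniformly in $j$ and in its parameters. Approximating both factors by operators with disjoint supports gives

$$\|[A_j,B]\|\le C_q\|B\|_q(1+|j|)^{-q}.\tag{A.1}$$

The same approximation shows that $\sum_j[A_j,B]\in\mathcal D$ for $B\in\mathcal D$.

We use three standard consequences of Lieb–Robinson bounds. For (L1) and (L2) see [14], Sections 3–5, and [1]. For (L3) see [8].

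(L1) For $0\le s\le1$, the dynamics $\tau_t^{\Lambda,s}$ converge in norm on each observable to a dynamics $\tau_t^s$. The limit does not depend on the boundary terms and preserves $\mathcal D$. Uniformly in $\Lambda$, $j$ and $s$,

$$d_r\big(T^{-j}\tau_t^{\Lambda,s}(Z_j)\big)\le C\min\{1,e^{C|t|-r}\}.$$

(L2) Let $D_j^\Lambda(s)$, $j\in\Lambda$, $0\le s\le1$, be self-adjoint, norm continuous in $s$ and uniformly local. Suppose that they converge for each $j$ and $s$ to $T^jD_0(s)$. Then the Heisenberg evolutions generated by $\sum_jD_j^\Lambda(s)$, and their inverses, preserve uniform locality uniformly in $\Lambda$ and $s$. They converge in norm on each observable to automorphisms that commute with $T$.

(L3) If nearest-neighbour Hamiltonians with uniformly bounded terms have unique ground states and a uniform gap, then truncated correlations of local observables decay exponentially in the distance, uniformly in the volume.

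**A.2. Monotonicity in the field.** The domination by the two-point function used below goes back to Simon [18].

LEMMA A.1. *For every $\Lambda$ and $h\ge0$, $H_\Lambda(h)$ has a unique ground state and a gap at least $m$.*

PROOF. By the Perron–Frobenius theorem, the ground state $\psi$ is unique and strictly positive in the $Z$-basis. Let $E$ be its energy. For real functions $f,f'$ of the spins put

$$C_h(f,f';t)=\langle f\psi,e^{-t(H_\Lambda(h)-E)}f'\psi\rangle-\langle\psi,f\psi\rangle\langle\psi,f'\psi\rangle.$$

This expression is symmetric in $f$ and $f'$. By the Trotter formula, it is a limit of covariances in classical Ising ferromagnets with nonnegative external fields.

Two inequalities pass to this limit. By the FKG inequality [6], $C_h(f,f';t)\ge0$ for increasing $f$ and $f'$. By the GHS inequality [7], $C_h(Z_j,Z_l;t)$ is nonincreasing in $h\ge0$.

Let $M=\sum_{j\in\Lambda}Z_j$. Given $f$, choose $c$ so that both $cM+f$ and $cM-f$ are increasing. Then

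$$C_h(f,f;t)\le c^2C_h(M,M;t)\le c^2C_0(M,M;t)\le c^2|\Lambda|^2e^{-mt},$$

where the last step uses the gap in Lemma 3.1. Every real vector has the form $f\psi$, so the gap of $H_\Lambda(h)$ is at least $m$. $\square$

**A.3. The two-kink matrix element.** The zero-field form factors of the spin are known; see [11]. We derive the one we need, in our normalization, by a Wiener–Hopf argument.

LEMMA A.2. *Let $\zeta=\gamma(Z_0)\Omega$ and $f_{jl}=\langle c_j^*c_l^*\Omega,\zeta\rangle$. Then, for $r\ge1$,*

$$\sum_jf_{j,j+r}=-\tfrac12\mu g^r.$$

PROOF. Let $\Pi_+$ and $\Pi_-$ be the projections of $\ell^2(\mathbb Z)$ onto the bonds $j\ge0$ and $j<0$, and put $\sigma=\Pi_+-\Pi_-$. Write $v=v(S)$, $\bar v=v(S^{-1})$ and $O=e^{-\Theta}=\bar vv^{-1}$.

By (2.1), $Z_0a=\sigma aZ_0$ and $Z_0b=\sigma bZ_0$, componentwise. Apply $\gamma$, act on $\Omega$, and use $b\Omega=ia\Omega$. This gives

$$iO\sigma\,a\zeta=\sigma O\,b\zeta.$$

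Since $\langle\Omega,\zeta\rangle=\mu$, we have

$$\langle c_l^*\Omega,a_j\zeta\rangle=\mu\delta_{jl}+f_{jl},\qquad\langle c_l^*\Omega,b_j\zeta\rangle=i(\mu\delta_{jl}-f_{jl}).$$

Therefore $O\sigma(\mu+f)=\sigma O(\mu-f)$. Equivalently,

$$\Pi_+O(\Pi_+f-\mu\Pi_-)=0,\qquad\Pi_-O(\Pi_-f-\mu\Pi_+)=0.\tag{A.2}$$

The operators $v^{\pm1}$ preserve the range of $\Pi_+$, and $\bar v^{\pm1}$ preserve that of $\Pi_-$. So we may drop $\bar v$ from the first equation and $v^{-1}$ from the second. We obtain

$$\Pi_+f=\mu\,v\Pi_+v^{-1}\Pi_-,\qquad\Pi_-f=\mu\,\bar v^{-1}\Pi_-\bar v\,\Pi_+.$$

Only the first of these matrices has entries below the diagonal.

Write $v(z)=\sum_nx_nz^n$ and $1/v(z)=\sum_ny_nz^n$. For each $n\ge1$ there are $n$ pairs $j<0\le l$ with $l-j=n$. Hence

$$\sum_jf_{j+r,j}=\mu\sum_{n=1}^rn\,y_nx_{r-n}=\mu\,[z^r]\,zv(z)\Big(\frac1{v(z)}\Big)'=\mu\,[z^r]\frac{gz}{2(1-gz)}=\frac{\mu g^r}2.$$

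The claim follows because $f$ is antisymmetric. $\square$
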